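\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Orientational order in Flory's model of a semiflexible\\ polymer on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a single self-avoiding polygon on a large square torus, with a weight $w$ for each bend and a weight $y$ for each site that it does not visit. The case $y=0$, a Hamiltonian cycle with a bending energy, is Flory's model of polymer melting. We prove that, for every $y\in[0,1)$, there is long-range orientational order as soon as $w$ is small enough. For $y>1$ and small $w$ the polygon is microscopic. The ordered phase was predicted in 1956 and has been seen numerically; to our knowledge this is the first proof that it exists.
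\end{abstract}

\section{Introduction and results}

In 1956, Paul Flory argued that stiffness and excluded volume are enough to make long chain molecules order~\cite{Fl56}. Think of a chain as a self-avoiding lattice path which pays a fixed energy each time it turns. If the chain has plenty of room, it turns now and then and forgets its direction, and stiffness only sets the scale on which this happens. If it has to fill space, a straight piece forces its neighbours either to run parallel to it or to turn. At low temperature the whole system should then select a direction, although there is no attraction.

Flory's mean-field calculation gave a discontinuous transition to a perfectly ordered state, and this prediction has been debated ever since. Gujrati and Goldstein~\cite{GG81} proved that the entropy is positive at every positive temperature, so that the order cannot be perfect. For the fully packed chain on $\bbZ^2$, the transfer-matrix computations of Saleur~\cite{Sa86} and the field theory of Jacobsen and Kondev~\cite{JK04} indicate a continuous transition. Aristoff and Radin~\cite{AR11} simulated a polygon of variable density and reported a first order transition to a nematic phase. These works are concerned with the nature of the transition. As far as we know, even the existence of the ordered phase has remained unproved.

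\medskip
The closest rigorous result concerns a variant due to Nagle~\cite{Na74}, in which the chain is replaced by an arbitrary number of loops covering the lattice. This is the six-vertex F-model, whose free energy and order parameter were computed by Lieb~\cite{Li67} and Baxter~\cite{Ba73}. For a single flexible chain, Duminil-Copin, Kozma and Yadin~\cite{DKY14} showed that the supercritical phase is space-filling. Orientational order is also known for several gases of rigid particles: polydisperse rods (Ioffe, Velenik and Zahradn\'ik~\cite{IVZ06}), long rods of one length~\cite{DG13,He26a}, interacting dimers~\cite{JL18,He26b} and $2\times2$ squares~\cite{HP22}. These gases have local interactions, and the proofs use an exact solution, a cluster expansion or reflection positivity.

None of these tools seems to be available for a single chain. The cheapest excitation of an array of horizontal lines is a \emph{fold}, in which two neighbouring lines are cut and reconnected by two hairpins. It has four bends, so that folds are typically a distance $w^{-4}$ apart along a line, where $w$ is the weight of a bend. But two consecutive folds between the same two lines cut off a closed loop, however distant they are, and this is forbidden. The excitations thus interact through a global constraint, whose effect does not become small at low temperature.

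\bigskip
We now define the model. Let $\bbT=(\bbZ/L\bbZ)^2$, with $L$ even. A \emph{polygon} is a simple cycle in $\bbT$. A site is \emph{vacant} if the polygon does not visit it. Otherwise it is \emph{horizontal}, \emph{vertical} or a \emph{bend}, according to the directions of its two edges. Let $B(X)$ and $V(X)$ be the numbers of bends and of vacant sites of $X$. For $0<w\le1$ and $y\ge0$, set
\begin{equation}\label{measure}
\mu_L(X)=\frac1Z\,w^{B(X)}y^{V(X)},\qquad Z=\sum_{X\text{ polygon}}w^{B(X)}y^{V(X)},
\end{equation}
with $0^0=1$. We put $\sigma_u=1$ if $u$ is horizontal, $\sigma_u=-1$ if it is vertical, and $\sigma_u=0$ otherwise.

\begin{rem}
For $y=0$ this is Flory's model on Hamiltonian cycles. For $y>0$ it is the self-avoiding polygon with fugacity $1/y$ per step and a bending energy, as in~\cite{AR11}.
\end{rem}

Our main result is the second part of the following theorem. The first part is elementary, and shows that the condition $y_0<1$ cannot be replaced by $y_0>1$.

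\begin{thm}\label{thm_main}
\begin{enumerate}
\item If $y>1+2w$, the expected length of the polygon is bounded uniformly in $L$.
\item For every $y_0\in(0,1)$ there are $w_0>0$ and $C<\infty$ with the following property. If $w\le w_0$, $0\le y\le y_0$ and $L\ge L_0(w,y_0)$, then
\begin{equation}\label{LRO}
\mu_L(\sigma_u\sigma_v)\ge1-Cw^4\qquad\text{for all }u,v\in\bbT .
\end{equation}
\end{enumerate}
\end{thm}

The same estimates show that the rotation symmetry is broken in infinite volume, and that the free energy has a corner as a function of an orienting field.

\begin{thm}\label{thm_states}
Let $w$ and $y$ be as in part 2 of Theorem~\ref{thm_main}.
\begin{enumerate}
\item Every weak limit point of $\mu_L$, as $L\to\infty$, has the form $\frac12(\mu^h+\mu^v)$, where $\mu^h$ is translation invariant, $\mu^v$ is its rotation by $\pi/2$, and
$\mu^h(0\text{ is horizontal})\ge1-Cw^4$.
\item For every real $t$,
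\[
\liminf_{L\to\infty}\frac1{L^2}\log\mu_L\Bigl(e^{t\sum_u\sigma_u}\Bigr)\ge(1-Cw^4)|t| .
\]
\end{enumerate}
\end{thm}

We make no claim about the order of the transition, about other boundary conditions, or about three dimensions.

\medskip
Our setting resembles that of~\cite{IVZ06}. If the activity of a rod does not depend on its length, then the weight of a gas of rods sits on Ising-like contours between horizontal and vertical regions, up to one-dimensional corrections. These corrections are absorbed into \emph{super-contours}, and the rotation symmetry makes the free energies of the two phases equal. Now a polygon is precisely such a gas: its straight pieces are rods, each of activity $w$. We borrow the division into horizontal and vertical regions, and the term super-contour, in Section~\ref{sec_contours}. As in the theory of restricted ensembles~\cite{BS89}, the cheapest excitations are kept apart from the others.

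Two further ingredients deal with the global constraint. In Section~\ref{sec_closing} we sum over folds along one-dimensional cells of length $w^{-4}$, and show that loops can be joined into one polygon at a cost much smaller than that of a bend. In Section~\ref{sec_pert} we make use of the rotation symmetry without any expansion. We stack independent samples, regard their vertical regions as transparent, and look through the stack. What we see is horizontal, and has lost the large contours but almost none of the bulk free energy. The stack is a version of Matheron's dead leaves model~\cite{Ma68}, and its entropy is bounded by the argument behind Shearer's inequality~\cite{CGFS86}. That inequality was brought to spin systems by Kahn~\cite{Ka01}, and was combined with a Peierls argument, in a different way, by Peled and Spinka~\cite{PS20}.

\section{Contours and their weights}\label{sec_contours}

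\subsection{The setup}
Fix $y_0\in(0,1)$ and let $0\le y\le y_0$. Set
\[
\tau=-\log w,\qquad \eta=-\log y\ \ge\ \eta_0=-\log y_0,\qquad D=\lceil w^{-4}\rceil,\qquad\delta=\tfrac1{40}.
\]
Positive constants $c,C$ depend only on $y_0$. Throughout, $w$ is small enough in terms of $y_0$, and $L$ is large enough in terms of $w$ and $y_0$. When $y=0$, objects containing a vacant site have weight zero and are left out of all sums.

A \emph{configuration} is a set of edges in which every site has degree $0$ or $2$, that is, a family of disjoint \emph{loops}. A site has seven possible states. Horizontal and vertical sites are called \emph{straight}; bends and vacant sites are called \emph{defects}. The energy is $\En=\tau B+\eta V$, and we use the same notation for any part of a configuration.

Distances are taken in the sup norm. ``Connected'' refers to nearest neighbours, and ``$*$-connected'' to steps of length one in the sup norm. We shall use two simple facts.
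\begin{itemize}
\item[(F1)] Neighbouring straight sites have the same orientation, since otherwise they would disagree about the edge between them.
\item[(F2)] In a rectangle without bends, the row of a horizontal site is entirely horizontal and the column of a vertical site is entirely vertical. Hence the two orientations cannot both occur in it.
\end{itemize}
By (F1), a configuration having at least one defect is determined by its defects and their states.

\subsection{Contours}
A \emph{contour} $\gamma$ is a $*$-connected component of the set of sites within distance $1$ of a defect, together with the states of the defects it contains. If $n(\gamma)$ is the number of these defects, then
\begin{equation}\label{size}
|\gamma|\le9\,n(\gamma)\le 9\,\En(\gamma)/\eta_0 .
\end{equation}
A site at distance exactly $1$ from $\gamma$ belongs to no contour. The $3\times3$ box around it therefore consists of straight sites of one orientation.

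A contour is \emph{long} if its diameter is at least $L/4$, in which case $n(\gamma)\ge cL$. Otherwise it is \emph{short}, and can be lifted to $\bbZ^2$. We use the following theorem of Kesten, in the form proved by Tim\'ar~\cite{Ti13}: if $A\subset\bbZ^2$ is finite and $*$-connected, and $A'$ is a connected component of $\bbZ^2\setminus A$, then the sites of $A'$ at distance $1$ from $A$ form a connected set. By (F1), each component of the complement of a short contour thus comes with an orientation. The orientation of the unbounded component is called the orientation of $\gamma$, and the complement of that component is the \emph{hull} $\bar\gamma$. The hulls of two short contours are nested, or are at distance at least $2$. To \emph{erase} $\gamma$ is to make all sites of $\bar\gamma$ straight, with the orientation of $\gamma$. The result is again a configuration.

A \emph{horizontal fold} of length $k\ge0$ is made from two neighbouring horizontal lines, by removing $k+1$ consecutive edges from the lower one and the $k+1$ edges above them, and joining the free ends by two vertical edges. It has four bends and $2k$ vacant sites. Making a fold of length $0$ is called \emph{flipping} a plaquette. Vertical folds are defined by rotation. A contour is \emph{light} if its defects form a single fold of length at most $\tau^2$, and \emph{heavy} otherwise. Since a light contour is a $(k+4)\times4$ rectangle or its rotation,
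\begin{equation}\label{light}
\sum_{\gamma\ni0,\ \gamma\text{ light}}e^{-\En(\gamma)+\eta_0n(\gamma)/2}\le Cw^4\sum_{k\ge0}(k+4)e^{-\eta_0k}\le Cw^4 .
\end{equation}

\begin{lem}\label{lem_five}
Every heavy contour has energy at least $5\tau$.
\end{lem}
\begin{proof}
This is clear for long contours. Let $\gamma$ be short and, say, horizontal. Fill each component of $\bbZ^2\setminus\gamma$ with straight sites of the corresponding orientation. We obtain a configuration whose only defects are those of $\gamma$. If a row is not entirely horizontal, its first and last non-horizontal sites are two distinct bends. A bend has a vertical edge, so there are at least two such rows.

Suppose that $\gamma$ has at most four bends. Then there are exactly two such rows, they are adjacent, and there is no vertical site. The sites between the two bends of a row must be vacant. So $\gamma$ is a fold, its length exceeds $\tau^2$, and $\En(\gamma)\ge4\tau+2\eta_0\tau^2\ge5\tau$.
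\end{proof}

\subsection{Super-contours}
Two heavy contours are \emph{linked} if there is a horizontal or vertical lattice segment, of length at most $2D$, with one end in each of them. A \emph{super-contour} $\Gamma$ is a connected component of the heavy contours of a configuration, for this relation. Light contours do not belong to super-contours.

\begin{lem}\label{lem_sum}
The sum over all possible super-contours containing the origin satisfies
\[
\sum_{\Gamma\ni0}e^{-(1-2\delta)\En(\Gamma)}\le w^{9/2}.
\]
\end{lem}

\subsection{Proof of Lemma~\ref{lem_sum}}
We use a standard bound of Koteck\'y--Preiss type~\cite{KP86}. Let $z,a\ge0$ be functions on the vertices of a finite graph, with
\begin{equation}\label{KP}
\sum_{R'\sim R}z(R')e^{a(R')}\le a(R)\qquad\text{for all }R .
\end{equation}
Then the sum of $\prod z$ over the connected sets containing $R$ is at most $z(R)e^{a(R)}$. This follows by induction on the maximal size of the sets: removing $R$ leaves connected sets rooted at distinct neighbours of $R$, so the sum is at most $z(R)\prod_{R'\sim R}(1+z(R')e^{a(R')})$.

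\medskip\noindent
\textsc{Step 1: single contours.} Cut the vacant set into maximal horizontal rods, and stack rods that lie exactly on top of each other into maximal rectangles.

Each of these rectangles of area less than $L$ has a bend within distance $1$. Indeed, let $I$ be its top rod, and suppose that there is no bend within distance $1$ of $I$. The two sites at the ends of $I$ are then vertical, and by (F2) so are the sites above them. The sites above $I$ are not horizontal, by (F2), and not vertical, because $I$ is vacant. They form a copy of $I$, which contradicts maximality.

A contour $\gamma$ therefore has at most $8B(\gamma)$ rectangles of area less than $L$. Call \emph{pieces} its rectangles and its bends, the latter with their states. The pieces determine $\gamma$, and form a connected family if we declare pieces within distance $3$ to be adjacent. Put
\[
z(R)=w^{\delta/10}e^{-\delta\eta_0|R|/2},\qquad a(R)=\delta\eta_0|R|/4 .
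\]
Then $e^{-\delta\En(\gamma)}\le\prod_Rz(R)$: the bends supply the factors $w^{\delta/10}$ for themselves and for the rectangles of area less than $L$, and a larger rectangle supplies its own. A given site lies in at most $s^2$ rectangles of area $s$, so $\sum_{R\ni0}z(R)e^{a(R)}\le Cw^{\delta/10}$. Thus \eqref{KP} holds, and $\sum_{\gamma\ni0}e^{-\delta\En(\gamma)}\le1$. By Lemma~\ref{lem_five},
\begin{equation}\label{heavy}
\sum_{\gamma\ni0,\ \gamma\text{ heavy}}e^{-(1-3\delta)\En(\gamma)}\le e^{-5\tau(1-4\delta)}=w^{9/2}.
\end{equation}

\medskip\noindent
\textsc{Step 2: links.} Now take heavy contours as vertices, with $z=e^{-(1-2\delta)\En}$ and $a=\delta\En$. A contour linked to $\gamma$ contains one of at most $9D|\gamma|$ sites. By \eqref{size} and \eqref{heavy}, the left-hand side of \eqref{KP} is at most $CDw^{9/2}\En(\gamma)\le\delta\En(\gamma)$. The lemma now follows from \eqref{heavy}. \qed

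\section{Closing the chain along one-dimensional cells}\label{sec_closing}

Partition $\bbZ/L\bbZ$ into intervals with lengths in $[D,2D)$, and use this partition to cut every row of $\bbT$ into \emph{cells}. The cells form a discrete torus of their own, with at most $L^2/D$ elements, and distances between cells are measured in that torus. The length $D$ is chosen so that the total weight of the folds along one cell is of order one.

Let $S$ be a set of cells. We identify it with its union, but $|S|$ always denotes the number of cells. A non-empty configuration $Y$ is \emph{$S$-admissible} if
\begin{itemize}
\item[(A1)] each site of $S$ is horizontal, or is a defect of a horizontal light contour of $Y$;
\item[(A2)] there is a connected set of sites, the \emph{sea}, which meets every loop of $Y$, and such that all sites within distance $1$ of it are horizontal.
\end{itemize}
Let $G(Y,S)$ be the graph on $\bbT$ formed by the edges of $Y$ and all lattice edges with both ends in $S$. Let $N(Y,S)$ be the number of its components that contain a loop of $Y$.

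\begin{lem}\label{lem_close}
For every set $S$ of cells,
\[
\sum_{Y\ S\text{-admissible}}e^{-\En(Y)}L^{-4N(Y,S)}\le3\,\tau^{3|S|}\,Z .
\]
\end{lem}
\begin{proof}
Fix $Y$. Let $\cA$ be the set of its light contours having a defect in $S$, and let $Y^0$ be obtained by erasing them. All sites of $S$ are horizontal in $Y^0$.

Call a plaquette \emph{free} if its four sites are horizontal in $Y$ and the coordinates of its lower left corner have an even sum. Distinct free plaquettes have no common edge. A \emph{strip} is a pair of cells of $S$, one directly above the other. Consider the multigraph whose vertices are the loops of $Y^0$, with three kinds of edges:
\begin{enumerate}
\item each strip joins the loops containing its two cells;
\item each fold in $\cA$ joins the loops containing the two segments restored by erasing it;
\item each free plaquette joins the loops containing its two horizontal edges.
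\end{enumerate}
The two ends of any edge of $G(Y,S)$ lie on loops of $Y^0$ that are equal or are joined by an edge of kind 1 or 2. Moreover each loop of $Y^0$ meets a loop of $Y$. So the first two kinds leave at most $N=N(Y,S)$ components. Each of these meets the sea, and two neighbouring sites of the sea lie on the same loop or on a common free plaquette. The whole multigraph is therefore connected.

Choose a spanning tree $\cT_1\cup\cT_2\cup\cT_3$ by a fixed rule: take a maximal forest $\cT_1$ of strips, extend it as far as possible by a set $\cT_2$ of folds, and complete it by a set $\cT_3$ of free plaquettes. Then $|\cT_1|\le|S|$ and $|\cT_3|<N$.

Every strip contains at least $w^{-4}/(2\tau^2)$ free plaquettes. Indeed, by (A1) its defects belong to folds, each occupying at most $\tau^2+2$ columns. Defects of different contours are at distance at least $4$, so consecutive folds are separated by at least three columns. Hence any $\lfloor\tau^2\rfloor+7$ consecutive columns of the strip contain a free plaquette.

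Choose one free plaquette in each strip of $\cT_1$. None of these belongs to $\cT_3$, since the two loops of any strip are already connected by $\cT_1$. Starting from $Y^0$, flip the chosen plaquettes and those of $\cT_3$, and put back the folds of $\cT_2$. These operations involve disjoint sets of edges. They follow the edges of a tree, so each of them merges two different loops. The outcome is a polygon $X'$, and
\begin{equation}\label{weight}
e^{-\En(Y)}\le e^{-\En(X')}\,w^{-4|\cT_1|-4|\cT_3|}\prod_{\gamma\in\cA\setminus\cT_2}e^{-\En(\gamma)} .
\end{equation}

The triple $(X',\cT_3,\cA\setminus\cT_2)$ determines $Y$ and the chosen plaquettes. To see this, first undo the flips in $\cT_3$. No fold of $\cT_2$ has a vertical edge inside a strip, since it would then close a circuit with $\cT_1$. So the remaining vertical edges with both ends in $S$ are exactly those of the chosen plaquettes. Undo these flips and put back the folds of $\cA\setminus\cT_2$; this gives $Y$.

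Average \eqref{weight} over the at least $(w^{-4}/2\tau^2)^{|\cT_1|}$ choices, multiply by $L^{-4N}\le L^{-4|\cT_3|}$, and sum over $Y$. The sum in the lemma is then at most
\[
(2\tau^2)^{|S|}\;Z\;\bigl(1+w^{-4}L^{-4}\bigr)^{L^2}\prod_{\gamma\text{ light},\ \gamma\cap S\neq\emptyset}\bigl(1+e^{-\En(\gamma)}\bigr).
\]
The third factor is at most $3$. By \eqref{light}, the last one is at most $\exp(CDw^4|S|)\le e^{C|S|}$.
\end{proof}

Let $H$ denote Shannon entropy. Recall that $H(Y)-\bbE f(Y)\le\log\sum e^{-f}$ for a random variable $Y$ with finitely many values. We apply this conditionally on $S$. If $(Y,S)$ is a random pair such that $Y$ is almost surely $S$-admissible, we obtain
\begin{equation}\label{variational}
\log Z\ge H(Y\mid S)-\bbE\,\En(Y)-3\log\tau\;\bbE|S|-4\log L\;\bbE N(Y,S)-\log3 .
\end{equation}

\section{Perturbation theory}\label{sec_pert}

\subsection{Walls and drops}
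If all contours of a super-contour $\Gamma$ are short, let $\bar\Gamma$ be the union of their hulls and let $m(\Gamma)=|\bar\Gamma|$. Otherwise put $m(\Gamma)=L^2$. In both cases \eqref{size} gives
\begin{equation}\label{iso}
\En(\Gamma)\ge c\sqrt{m(\Gamma)} .
\end{equation}
Suppose that a contour of $\Gamma'$ lies in the hull of a contour $\gamma$ of another super-contour $\Gamma$. Then all of $\Gamma'$ lies in $\bar\gamma$, because a linking segment leaving $\bar\gamma$ would meet $\gamma$. In particular $m(\Gamma')<m(\Gamma)$.

Fix an integer $\ell$ with $1\le\ell\le L^{1/4}$, and let $X$ be a polygon. Its super-contours with $m\ge\ell$ are called \emph{walls}; the others are \emph{small}. By the last observation, no wall meets the hull of a small super-contour. Consider the light contours and the small super-contours of $X$ that do not lie in the hull of another small super-contour. Each of them defines a \emph{drop} $\Delta$, which consists of its hull, called the \emph{support} of $\Delta$, and of the states of all sites in this hull. We call the drop light or heavy accordingly. We write $m(\Delta)$ for the number of sites in the support, and $\En(\Delta)$ for the energy it contains. Supports of different drops are at distance at least $2$.

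Erasing the outermost contours of all drops gives a configuration $P=P(X)$, the \emph{pattern}, whose defects are exactly those of the walls. The linking segments of a small super-contour avoid the walls. By (F1), $P$ thus has a single orientation on the support of a drop, and we call the drop horizontal or vertical accordingly. The polygon is determined by its pattern and its drops. All these definitions commute with the translations and rotations of $\bbT$.

Now let $X$ have law $\mu_L$. From here on $\Delta$ ranges over the possible \emph{horizontal} drops. Let $\xi_\Delta$ be the indicator that $\Delta$ is a drop of $X$, and let $p_\Delta=\bbE\xi_\Delta$. Set
\[
\rho_\ell=\frac1{L^2}\,\bbE\sum_{\Gamma\text{ wall}}\En(\Gamma),\qquad
M_\ell=\frac D{L^2}\sum_{\Delta\text{ heavy}}m(\Delta)^3p_\Delta,
\]
and
\[
\Phi=H(\xi\mid P)-\sum_\Delta p_\Delta\En(\Delta).
\]
One should think of $\Phi$ as the contribution of the horizontal regions to $\log Z$. We shall compare $\log Z$ with $2\Phi$ in both directions.

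\begin{lem}\label{lem_upper}
$\log Z\le2\Phi-\delta L^2\rho_\ell+L^2w^{9/2}e^{-c\sqrt\ell}+\log2$.
\end{lem}

\begin{lem}\label{lem_lower}
If $M_\ell\le\tau^{-2}$, then
$\log Z\ge2\Phi-C\dfrac{\log\tau}{\tau}L^2\rho_\ell-C(\log L)^2$.
\end{lem}

We write $s(p)$ for the entropy of a Bernoulli variable with mean $p$. For every real $t$,
\begin{equation}\label{bern}
s(p)\le tp+\log(1+e^{-t})\le tp+e^{-t}.
\end{equation}

\subsection{Proof of Lemma~\ref{lem_upper}}
We have $\log Z=H(X)-\bbE\,\En(X)$. By the rotation symmetry, the vertical drops have the same expected energy as the horizontal ones, and the same entropy given $P$. Subadditivity of entropy gives
\[
\log Z\le H(P)-L^2\rho_\ell+2\Phi .
\]
The pattern is determined by the walls and by one more bit, needed when there is no wall. Apply \eqref{bern} to the indicator of each possible wall $\Gamma$, with $t=(1-\delta)\En(\Gamma)$:
\[
H(P)\le\log2+(1-\delta)L^2\rho_\ell+\sum_{\Gamma:\,m(\Gamma)\ge\ell}e^{-(1-\delta)\En(\Gamma)} .
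\]
By \eqref{iso} and Lemma~\ref{lem_sum}, the last sum is at most $L^2w^{9/2}e^{-c\sqrt\ell}$. \qed

\subsection{Superposition of independent samples}
Mark the leftmost site of each cell. For a given pattern, a cell is \emph{singular} if it contains a bend or if its marked site is vacant. It is \emph{transparent} if it is not singular and its marked site is vertical; all other cells are \emph{opaque}. By symmetry, a given cell is transparent with probability at most $1/2$. By (F2), a cell containing a horizontal site of the pattern is opaque.

Let $X_1,X_2,\dots$ be independent samples of $\mu_L$, and let $\cP=(P_1,P_2,\dots)$ be their patterns. Let $U_k$ be the set of cells that are transparent for all of $P_1,\dots,P_{k-1}$; thus $U_1$ contains all cells. The \emph{territories} $T_k=U_k\setminus U_{k+1}$ almost surely partition the cells. If $K$ is the last index with $U_K\neq\emptyset$, then $\bbP(K>k)\le L^22^{-k}$, so that $\bbE K\le C\log L$.

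The \emph{halo} $J_\Delta$ of a drop is the set of cells within distance $r$ of a cell meeting its support, where $r=1$ for light drops and $r=4$ for heavy ones. A horizontal drop $\Delta$ of $X_k$ is \emph{kept} if $J_\Delta\subset U_k$. The cells meeting its support are then opaque for $P_k$, so they belong to $T_k$. Its halo avoids the earlier territories. Consequently the supports of all kept drops are at distance at least $2$ from each other. Let $Y$ be the configuration which agrees with the kept drops on their supports, and is horizontal everywhere else.

Finally we define the \emph{seam} $S$. A cell of $T_k$ belongs to $S$ if at least one of the following holds:
\begin{itemize}
\item[(S1)] it is within distance $4$ of a cell outside $U_k$;
\item[(S2)] it meets a contour belonging to a wall of $X_k$;
\item[(S3)] it meets the support of a heavy horizontal drop of $X_k$ which is not kept.
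\end{itemize}

\begin{lem}\label{lem_geom}
Almost surely, $Y$ is $S$-admissible and $N(Y,S)\le2K+1$.
\end{lem}
\begin{proof}
\textsc{Admissibility.} A cell meeting a kept heavy drop of $X_k$ does not satisfy (S1), by the choice of the halo. It does not satisfy (S2) or (S3) either, since a segment of the cell would then link two different super-contours of $X_k$. This proves (A1).

For (A2), take as the sea the complement of the kept supports. These supports are unions of hulls at mutual distance at least $2$. The outer boundary of each hull is connected and lies in the sea, so the sea is connected. All sites within distance $1$ of it are horizontal. A loop of $Y$ avoiding the sea would lie in one hull, and would be a loop of the corresponding $X_k$. This is impossible, because $X_k$ has only one loop and also visits the outer boundary of that hull.

\medskip\noindent
\textsc{Away from the seam.} We claim that $Y$ and $X_k$ agree at all sites of $T_k\setminus S$. A cell of $T_k\setminus S$ is opaque for $P_k$ and meets no wall, so it is horizontal in $P_k$. Every drop of $X_k$ meeting it is therefore horizontal. Such a drop is kept. For heavy drops this follows from (S3). For light drops it follows from (S1), since the cells meeting a light horizontal drop are within distance $3$ of each other. No kept drop of another sample meets $T_k$, and the claim follows. The same argument shows that a site of the sea lying in $T_k\setminus S$ belongs to no contour of $X_k$.

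\medskip\noindent
\textsc{The number of components.} The unions $\Lambda$ of the $N=N(Y,S)$ components form an $N$-dimensional vector space over $\mathbb F_2$. Let $\partial\Lambda$ be the set of lattice edges with exactly one end in $\Lambda$. Such an edge is not in $Y$, and has an end outside $S$. Let $\partial_k\Lambda$ consist of those with an end in $T_k\setminus S$. By (S1), the sites of a plaquette that lie outside $S$ all belong to one territory. Hence each plaquette contains an even number of edges of $\partial_k\Lambda$.

Record, for each $k\le K$, the parities of the numbers of edges of $\partial_k\Lambda$ on one fixed row and on one fixed column. This defines a linear map into $\mathbb F_2^{2K}$. If $N\ge2K+2$, its kernel contains a $\Lambda$ made of some, but not all, of the components. The plaquettes, the row and the column generate all cycles of $\bbT$. So for this $\Lambda$ each $\partial_k\Lambda$ is the edge boundary of a set of sites $\Lambda_k$. Since $X_k$ agrees with $Y$ on $T_k\setminus S$, it uses no edge of $\partial_k\Lambda$. Being connected, $X_k$ lies inside $\Lambda_k$ or inside its complement.

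On the other hand, the sea is connected and meets each of the $N$ components. Some edge $uv$ of $\partial\Lambda$ thus has both ends in the sea, with $u\in T_k\setminus S$ for some $k$. Then $u$ is in no contour of $X_k$, so $X_k$ visits both $u$ and $v$. These two sites lie on opposite sides of $\partial_k\Lambda$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem_lower}}
We apply \eqref{variational} to the pair $(Y,S)$ just constructed. Write $\rho=\rho_\ell$ and $M=M_\ell$.

\medskip\noindent
\textsc{Step 1: probability of meeting a wall.} For a set $J$ of cells, let $\varepsilon(J)$ be the probability that, in the pattern $P$, the set $J$ contains a singular cell or two cells whose marked sites have different orientations. By translation invariance, a given site is a bend of $P$ with probability at most $\rho/\tau$, and is vacant in $P$ with probability at most $\rho/\eta_0$. A cell is thus singular with probability at most $CD\rho/\tau$. By (F2),
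\begin{equation}\label{eps1}
\varepsilon(J)\le CD\rho/\tau\qquad\text{if $J$ is a rectangle of at most $81$ cells}.
\end{equation}
This covers the halos of light drops. For a heavy drop $\Delta$, add to $J_\Delta$ the segments of a spanning tree of links of its super-contour. The result is a connected set of at most $CDm(\Delta)$ sites. If it contains no defect of $P$, it has a single orientation by (F1). Hence
\begin{equation}\label{eps2}
\varepsilon(J_\Delta)\le CD\,m(\Delta)\rho\qquad\text{for heavy }\Delta .
\end{equation}

Let $b$ be a cell of $J$. If $b\in U_k$ and $J\not\subset U_k$, then $b$ is transparent for each of $P_1,\dots,P_{k-1}$, and for one of them the event defining $\varepsilon(J)$ occurs. So
\begin{equation}\label{straddle}
\sum_k\bbP(b\in U_k,\ J\not\subset U_k)\le\sum_{k\ge2}(k-1)2^{2-k}\varepsilon(J)=4\varepsilon(J).
\end{equation}
Say that $\Delta$ \emph{straddles} $U_k$ if $J_\Delta$ meets $U_k$ without being contained in it. Since $|J_\Delta|\le81m(\Delta)$,
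\begin{equation}\label{theta}
\theta_\Delta:=\sum_k\bbP(\Delta\text{ straddles }U_k)\le CD\,m(\Delta)^2\rho\qquad\text{for heavy }\Delta .
\end{equation}

Next let $\pi_\Delta\le1/2$ be the probability that all cells of $J_\Delta$ are transparent. A given marked site in $J_\Delta$ is vertical with probability at least $(1-\varepsilon(J_\Delta))/2$, so $\pi_\Delta\ge\frac12-\frac32\varepsilon(J_\Delta)$. Therefore
\begin{equation}\label{lambda}
\lambda_\Delta:=\sum_k\bbP(J_\Delta\subset U_k)=\frac1{1-\pi_\Delta}\quad\text{satisfies}\quad0\le2-\lambda_\Delta\le6\varepsilon(J_\Delta).
\end{equation}

\medskip\noindent
\textsc{Step 2: size of the seam.} For a cell $b$, let $J_b$ be the $9\times9$ rectangle of cells centred at $b$. By \eqref{straddle}, $b$ satisfies (S1) with probability at most $4\varepsilon(J_b)$.

Suppose that $b\in T_k$ satisfies (S2). Then $J_b$ contains a cell which is singular for $P_k$. Otherwise $J_b$ has no bend, the marked site of $b$ is horizontal, and $J_b$ contains a vacant site. By (F2) the whole row of this site in $J_b$ is vacant, including its marked sites, which is a contradiction. Since $P_k$ is independent of $U_k$, the probability of (S2) is at most $2\varepsilon(J_b)$.

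A drop contributing to (S3) straddles $U_k$, and meets at most $m(\Delta)$ cells. Using \eqref{eps1} and \eqref{theta}, we get
\begin{equation}\label{seam}
\bbE|S|\le\frac{L^2}D\cdot\frac{CD\rho}\tau+\sum_{\Delta\text{ heavy}}\theta_\Delta\,p_\Delta\,m(\Delta)\le CL^2\rho\Bigl(\frac1\tau+M\Bigr)\le\frac{CL^2\rho}\tau .
\end{equation}

\medskip\noindent
\textsc{Step 3: entropy of the seam.} The support of a heavy drop is connected in the graph which joins sites of a common row or column within distance $2D$. There are thus at most $(CD)^m\le w^{-5m}$ heavy drops with $m(\Delta)=m$ containing a given site. By \eqref{bern} with $t=10\tau m(\Delta)$,
\begin{equation}\label{entheavy}
D\sum_{\Delta\text{ heavy}}m(\Delta)^2s(p_\Delta)\le10\tau L^2M+DL^2\sum_{m\ge1}m^2w^{5m}\le\frac{CL^2}\tau .
\end{equation}
Given $\cP$, the seam is determined by the indicators $\xi_\Delta(X_k)$ of the heavy drops straddling $U_k$, $k\ge1$. As $U_k$ is independent of $X_k$, \eqref{theta} and \eqref{entheavy} yield
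\begin{equation}\label{entseam}
H(S\mid\cP)\le\sum_{\Delta\text{ heavy}}\theta_\Delta\,s(p_\Delta)\le\frac{CL^2\rho}\tau .
\end{equation}

\medskip\noindent
\textsc{Step 4: free energy of $Y$.} Order the possible drops in any way, and put
\[
\varphi_\Delta=H\bigl(\xi_\Delta\bigm|P,\ (\xi_{\Delta'})_{\Delta'<\Delta}\bigr)-p_\Delta\En(\Delta).
\]
By the chain rule, $\sum_\Delta\varphi_\Delta=\Phi$.

Given $\cP$, the configuration $Y$ determines the kept drops of each $X_k$. Indeed, the contours of $Y$ lying in $T_k$ are exactly the contours inside these drops, and the drops are recovered from them by grouping them into super-contours and taking the outermost hulls. The samples are independent given $\cP$, so $H(Y\mid\cP)$ is the sum over $k$ of the conditional entropies of the families $(\xi_\Delta(X_k):J_\Delta\subset U_k)$.

Expand each of these by the chain rule. Each term can only decrease if we condition on all the earlier indicators of $X_k$, including those outside the family. Since $U_k$ is independent of $X_k$, we obtain
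\[
H(Y\mid\cP)-\bbE\,\En(Y)\ge\sum_k\sum_\Delta\bbP(J_\Delta\subset U_k)\,\varphi_\Delta=2\Phi-\sum_\Delta(2-\lambda_\Delta)\varphi_\Delta .
\]
For light drops, \eqref{bern} gives $\varphi_\Delta\le e^{-\En(\Delta)}$. For heavy drops, $\varphi_\Delta\le s(p_\Delta)$. By \eqref{lambda}, \eqref{eps1}, \eqref{eps2}, \eqref{light} and \eqref{entheavy},
\begin{equation}\label{loss}
\sum_\Delta(2-\lambda_\Delta)\varphi_\Delta\le\frac{CD\rho}\tau\,L^2w^4+CD\rho\sum_{\Delta\text{ heavy}}m(\Delta)s(p_\Delta)\le\frac{CL^2\rho}\tau .
\end{equation}

\medskip
Finally, $H(Y\mid S)\ge H(Y\mid\cP,S)\ge H(Y\mid\cP)-H(S\mid\cP)$. Thus \eqref{entseam} and \eqref{loss} give
\[
H(Y\mid S)-\bbE\,\En(Y)\ge2\Phi-CL^2\rho/\tau .
\]
Insert this in \eqref{variational}, together with \eqref{seam} and the bound $\bbE N(Y,S)\le C\log L$ from Lemma~\ref{lem_geom}. This proves Lemma~\ref{lem_lower}. \qed

\section{Proofs of the main results}

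\subsection{Large super-contours are rare}
We claim that, for all $1\le\ell\le L^{1/4}$,
\begin{equation}\label{peierls}
\rho_\ell\le Cw^{9/2}e^{-c\sqrt\ell}+CL^{-2}(\log L)^2 .
\end{equation}
Take $w$ so small that the coefficient $C\log\tau/\tau$ in Lemma~\ref{lem_lower} is at most $\delta/2$. Lemmas~\ref{lem_upper} and~\ref{lem_lower} then give \eqref{peierls}, with constants independent of $\ell$, whenever $M_\ell\le\tau^{-2}$.

We check this condition by induction on $\ell$. For $\ell=1$ there are no heavy drops, so $M_1=0$. In general, a super-contour with $m(\Gamma)=m$ is a wall at level $m$ and has energy at least $1$. The expected number of such super-contours is therefore at most $L^2\rho_m$. If \eqref{peierls} holds at all levels below $\ell$, then
\[
M_\ell\le D\sum_{m<\ell}m^3\rho_m\le Cw^{1/2}+CDL^{-1}(\log L)^2\le\tau^{-2}.
\]
This proves \eqref{peierls}.

From now on $\ell=\lfloor L^{1/4}\rfloor$. By \eqref{iso} and \eqref{peierls},
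\begin{equation}\label{nowall}
\mu_L(\text{there is a wall})\le\frac{CL^2\rho_\ell}{\sqrt\ell}\longrightarrow0\qquad\text{as }L\to\infty,
\end{equation}
uniformly in $y\le y_0$. By translation invariance, for each site $u$,
\begin{equation}\label{inheavy}
\mu_L(u\text{ lies in the support of a heavy drop})\le\sum_{m<\ell}m\rho_m\le Cw^{9/2}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm_main}}
For the first part, divide all weights by $y^{L^2}$. The partition function is then at least $L^2w^4y^{-4}$, as one sees from the unit squares. The polygons of length $n$ through a given site have total weight at most $4y^{-n}(1+2w)^{n-1}$. So the expected length is at most $4w^{-4}y^4\sum_nny^{-n}(1+2w)^{n-1}$, which is finite when $y>1+2w$.

For the second part, we still have to bound the density of light contours. The Hamiltonian cycle which runs through the rows in alternating directions has $2L$ bends, so $\log Z\ge-2\tau L$. On the other hand, a polygon is determined by its super-contours and its light contours. Apply \eqref{bern} to their indicators, with $t=\En(\Gamma)$ for the former and $t=\En(\gamma)-\eta_0n(\gamma)/2$ for the latter. Lemma~\ref{lem_sum} and \eqref{light} give
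\[
\log Z=H(X)-\bbE\,\En(X)\le Cw^4L^2-\frac{\eta_0}2\,\bbE\sum_{\gamma\text{ light}}n(\gamma).
\]
Hence, for large $L$ and each site $u$,
\begin{equation}\label{inlight}
\mu_L(u\text{ is a defect of a light contour})\le Cw^4 .
\end{equation}

Let $\Omega^+$, respectively $\Omega^-$, be the event that the pattern is entirely horizontal, respectively entirely vertical. These events are translation invariant, and are exchanged by a rotation. If there is no wall, one of them occurs, by (F1). So by \eqref{nowall} each has probability tending to $1/2$.

On $\Omega^\pm$ we have $\sigma_u=\pm1$, unless $u$ lies in the support of a heavy drop or is a defect of a light contour. By \eqref{inheavy} and \eqref{inlight},
\begin{equation}\label{phase}
\mu_L(\sigma_u\ne\pm1\mid\Omega^\pm)\le Cw^4\qquad\text{for all }u\in\bbT .
\end{equation}
Together with \eqref{nowall}, this gives $\mu_L(\sigma_u\sigma_v\neq1)\le Cw^4$ for all $u,v$ and all large $L$, which proves \eqref{LRO}. \qed

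\subsection{Infinite volume states: proof of Theorem~\ref{thm_states}}
Extend configurations periodically to $\bbZ^2$. Along a sequence for which $\mu_L$ converges, pass to a subsequence for which $\mu_L(\,\cdot\mid\Omega^+)$ converges too, and call the limit $\mu^h$. It is translation invariant, and $\mu_L(\,\cdot\mid\Omega^-)$ converges to its rotation $\mu^v$. The first statement follows from $\mu_L(\Omega^\pm)\to1/2$ and \eqref{phase}.

For the second statement we may assume $t\ge0$, by symmetry. Jensen's inequality and \eqref{phase} give
\[
\mu_L\Bigl(e^{t\sum_u\sigma_u}\Bigr)\ge\mu_L(\Omega^+)\exp\Bigl(t\sum_u\mu_L(\sigma_u\mid\Omega^+)\Bigr)\ge\tfrac13\,e^{t(1-Cw^4)L^2}
\]
for all large $L$. \qed

\end{document}
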